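\documentclass[10pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{example}[theo]{Example}
\newcommand{\cqfd}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\medbreak\par}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\Bp}{\mathbf{B}_+}

\title{The generalized Hodge and Bloch conjectures for semiample complete intersections in an arbitrary variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
Let $X$ be any smooth complex projective variety, and let $Y$ be any smooth zero locus, of the expected dimension, of a section of a semiample vector bundle $E$. Let $U\subset Y$ be a Zariski open set avoiding the non-ample locus of $E$. Under the Lefschetz standard conjecture, we prove that $H^*(X)$ and $H^*(Y)$ have the same image in $H^*(U)$ if and only if $CH^*(X)_\Q\rightarrow CH^*(U)_\Q$ is universally surjective. In particular, if $E$ is ample and the vanishing cohomology of $Y$ has geometric coniveau $\geq c$, then $CH_i(Y)_\Q$ injects into $CH_i(X)_\Q$ for $i<c$. Voisin proved this when $X$ has trivial Chow groups and $Y$ is a very general complete intersection of very ample hypersurfaces.
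\end{abstract}

\section{Introduction}

Varieties are complex, and cohomology and Chow groups have rational coefficients. For $Y$ smooth and projective, $N^cH^k(Y)$ denotes the space of classes vanishing outside some closed algebraic subset of codimension $\geq c$. Its subspaces are said to have geometric coniveau $\geq c$. The generalized Hodge conjecture of Grothendieck \cite{Gr} and the generalized Bloch conjecture read as follows.

\begin{conj}\label{ghc}
A sub-Hodge structure of $H^k(Y)$ with no component of type $(p,q)$, $p<c$, lies in $N^cH^k(Y)$.
\end{conj}

\begin{conj}\label{gbc}
If $H^{p,q}(Y)=0$ whenever $p<c$ and $p\neq q$, the cycle class map is injective on $CH_i(Y)$ for $i<c$.
\end{conj}

By the method of Bloch and Srinivas, the conclusion of Conjecture \ref{gbc} forces $H^*(Y)$ to be spanned by $N^cH^*(Y)$ and by algebraic classes (see \cite[Theorem 0.2]{V1}). The difficulty is to go back from the geometric coniveau to the Chow groups. Voisin did this for general complete intersections. For an inclusion $j:Y\hookrightarrow X$ with $\dim Y=m$, put $H^m(Y)_{van}={\rm Ker}\,j_*\subset H^m(Y)$.

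\begin{theo}[Voisin \cite{V1}]\label{voisin}
Assume the Lefschetz standard conjecture. Let $X$ be a smooth projective variety whose cycle class map is injective in every degree, and let $Y$ be a very general complete intersection of very ample hypersurfaces in $X$. If $H^m(Y)_{van}$ has geometric coniveau $\geq c$, the cycle class map is injective on $CH_i(Y)$ for $i<c$.
\end{theo}

In \cite{V2}, Voisin dispenses with the standard conjecture at the price of a stronger notion of coniveau. Laterveer, Nagel and Peters \cite{LNP} extend that version to certain ambient varieties with finite-dimensional motive. These proofs spread cycles over the family of all $Y$, so they need $Y$ to move in a large linear system. For an individual variety, the general results we know assume finite dimensionality, nilpotence or the Bloch--Beilinson conjectures; see \cite{Ki,Vi,BV}, and \cite{BIL} for the kernel of $j_*$. For surfaces, a proof of Bloch's conjecture is given in the recent preprint \cite{OA}.

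We remove three hypotheses from Theorem \ref{voisin}. The variety $X$ is arbitrary, $Y$ need not be general or even move, and ampleness is required only along the open set on which cycles are studied.

Let $E$ be a vector bundle on $X$ and $\PP(E)$ its bundle of rank one quotients. We call $E$ \emph{semiample} if $\OO_{\PP(E)}(i)$ is globally generated for all large $i$. Ample bundles and globally generated bundles are semiample, as are their pull-backs and direct sums. The \emph{non-ample locus} $\Bp(E)$ is the image in $X$ of the union of the curves on which $\OO_{\PP(E)}(1)$ has degree $0$. It is closed, and it is empty when $E$ is ample.

From now on, $X$ is smooth, projective and connected, $E$ is semiample of rank $r$, and $j:Y\hookrightarrow X$ is the zero scheme of a section of $E$. We assume that $Y$ is smooth of dimension $m=\dim X-r\geq1$.

\begin{theo}\label{main}
Assume the Lefschetz standard conjecture. For a Zariski open set $U\subset Y$ disjoint from $\Bp(E)$, the following are equivalent.

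(i) $H^*(X)$ and $H^*(Y)$ have the same image in $H^*(U)$.

(ii) The restriction $CH^*(X\times S)\rightarrow CH^*(U\times S)$ is surjective for every smooth projective variety $S$.
\end{theo}

\begin{coro}\label{cor1}
Assume the Lefschetz standard conjecture. Suppose that $Y\cap\Bp(E)$ has codimension $\geq c$ in $Y$, and that
$$H^*(Y)=j^*H^*(X)+N^cH^*(Y).$$
Then, for $i<c$, the map $j_*:CH_i(Y)\rightarrow CH_i(X)$ is injective and the map $j^*:CH^i(X)\rightarrow CH^i(Y)$ is surjective.
\end{coro}

The next special case already contains Theorem \ref{voisin}.

\begin{coro}\label{cor2}
Assume the Lefschetz standard conjecture. Let $E$ be ample, and suppose that the cycle class map is injective on $CH_i(X)$ for $i<c$. If $H^m(Y)_{van}$ has geometric coniveau $\geq c$, the cycle class map is injective on $CH_i(Y)$ for $i<c$. The converse holds if $2c\leq m$.
\end{coro}

Since Conjecture \ref{ghc} implies the standard conjecture, we also obtain a relative form of Conjecture \ref{gbc} from Conjecture \ref{ghc} alone.

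\begin{coro}\label{cor3}
Assume Conjecture \ref{ghc} for all varieties. Suppose that $Y\cap\Bp(E)$ has codimension $\geq c$ in $Y$, and that $H^{p,q}(X)\rightarrow H^{p,q}(Y)$ is onto for $p<c$ and all $q$. Then $CH_i(Y)\rightarrow CH_i(X)$ is injective for $i<c$.
\end{coro}

\begin{rema}{\rm
Two things are not achieved. First, the results are conditional. We apply the standard conjecture to auxiliary varieties of large dimension, while \cite{V1} uses only one of its consequences, for cycles of codimension $m$. Second, we do not deduce Conjecture \ref{gbc} from Conjecture \ref{ghc} for all varieties. Every connected $Y$ occurs in Theorem \ref{main}, as a section of a $\PP^1$-bundle over itself, but the theorem is then vacuous.}
\end{rema}

Here is the idea of the proof, for a divisor $Y$. Instead of deforming $Y$, we realize it as a component of the critical locus of a function $W$, and we let $W$ vary. The determinant of the vanishing cycles of $W$ yields an algebraic cycle supported over one value $s_0$ of $W(z_1)+\cdots+W(z_N)$. A partial trace of this cycle can be expressed by diagonals and by classes coming from $X$. On the other hand it is trivial along $Y$, because $s_0$ is not a sum of too few critical values of $W$. This gives a relation in the Chow ring of a power of $Y$, from which the theorem follows.

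Several ingredients are borrowed. Lemma \ref{spread} adapts the spreading argument of \cite{V1}. Our relation is used much as Kimura \cite{Ki} uses the vanishing of an exterior power. Determinants of additive convolutions are familiar from the Fourier transform \cite{La}, and determinant cycles on powers of curves were constructed by Schoen \cite{Sc}. The link between singular fibers and algebraic cycles appears in Thomas \cite{Th}. The map $\Phi$ of Section \ref{secrel} is a simple form of the localization by cosections of Kiem and Li \cite{KL}.

Section \ref{sec1} collects what we need from the standard conjecture. Theorem \ref{main} is proved in Section \ref{sec2}. Section \ref{sec3} contains the proofs of the corollaries and some examples.

\section{Remarks on the Lefschetz standard conjecture}\label{sec1}

The conjecture asserts that, on every smooth projective variety, the inverses of the hard Lefschetz isomorphisms are algebraic. Over $\mathbb{C}$ it implies that homological and numerical equivalence coincide \cite[\S3]{Kl}, hence that homological motives form a semisimple abelian category \cite{Ja}. We use only these two consequences, and we assume them in Sections \ref{sec1} and \ref{sec2}.

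\begin{lemm}\label{theta}
Under condition (i) of Theorem \ref{main}, there is a cycle $\theta\in CH^m(Y\times Y)$, homologous to $\Delta_Y$, whose restriction to $U\times Y$ comes from $X\times Y$.
\end{lemm}
{\bf Proof.} Let $\zeta:\widetilde Z\rightarrow Y$ be a resolution of $Z=Y\setminus U$. The kernel of $H^*(Y)\rightarrow H^*(U)$ is the image of $\zeta_*$ \cite[8.2.8]{De}. So (i) says that
$$j^*+\zeta_*:H^*(X)\oplus H^*(\widetilde Z)\rightarrow H^*(Y)$$
is onto. By semisimplicity, the underlying morphism of homological motives has a right inverse. Thus $\Delta_Y$ is homologous to $j^*\circ\alpha+\zeta_*\circ\beta$ for some algebraic correspondences $\alpha,\beta$. Let $\theta$ be the transpose of this sum. Its first term comes from $X\times Y$, and its second term is supported on $Z\times Y$.
\cqfd

\begin{lemm}\label{sky}
Let $F:P\rightarrow\A^1$ be a nonconstant projective morphism, with $P$ smooth and connected of dimension $D$. Suppose that the skyscraper sheaf $\Q_s$ is a direct summand of $RF_*\Q[D]$. Then $P_s\times P_s$ carries a $D$-dimensional cycle $\Omega$ whose intersection number with $\Delta_P$ in $P\times P$ is nonzero.
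\end{lemm}
{\bf Proof.} The hypothesis implies that $H^D_{P_s}(P)\rightarrow H^D(P_s)$ is nonzero. The source has weights $\geq D$ and the target has weights $\leq D$, so the map is nonzero on ${\rm Gr}^W_D$. Let $\widetilde P_s$ be a resolution of $P_s$. By \cite[8.2.5]{De} and duality, $H_D(\widetilde P_s)$ maps onto ${\rm Gr}^W_D$ of the source, and ${\rm Gr}^W_D$ of the target injects into $H^D(\widetilde P_s)$. Hence the composite $H_D(\widetilde P_s)\rightarrow H^D(\widetilde P_s)$ is nonzero.

This composite is induced by the pull-back of $\Delta_P$ to $\widetilde P_s\times\widetilde P_s$, which is therefore not numerically trivial. Take a cycle having nonzero intersection number with it, and push it forward to $P_s\times P_s$.
\cqfd

\section{Proof of Theorem \ref{main}}\label{sec2}

Call a class on $U\times S$ \emph{ambient} if it is restricted from $X\times S$. Ambient classes are stable under products and under correspondences acting on $S$. Hence (ii) holds if and only if the restriction of $\Delta_Y$ to $U\times Y$ is ambient. Letting that restriction act on $H^*(Y)$, we see that (ii) implies (i). It remains to prove the converse, for nonempty $U$.

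\subsection{Reduction to divisors}

\begin{lemm}
It suffices to treat the case $r=1$.
\end{lemm}
{\bf Proof.} We use the Cayley trick. Let $r\geq2$ and let $\pi:X'=\PP(E)\rightarrow X$ be the projection. The section of $E$ defines a smooth divisor $Y'\in|\OO(1)|$. Consider $\iota:\pi^{-1}(Y)\hookrightarrow Y'$ and $p:\pi^{-1}(Y)\rightarrow Y$. In $Y'$, the subvariety $\pi^{-1}(Y)$ is the zero scheme of a regular section of ${\rm Ker}\,(\pi^*E\rightarrow\OO(1))$. So its class comes from $X'$, and
$$p_*\iota^*\iota_*p^*=(-1)^{r-1}.$$

Over $X\setminus Y$, the variety $Y'$ is a $\PP^{r-2}$-bundle. There, a class $\alpha\in H^*(Y')$ is a polynomial in $h=c_1(\OO(1))$, the Chern classes of $E$ and the classes $\pi_*(h^i\alpha)$, all of which extend to $X'$. It follows that
$$H^*(Y')=H^*(X')_{|Y'}+\iota_*p^*H^*(Y).$$
Let $U'$ be the complement in $Y'$ of $\pi^{-1}(Y\setminus U)$ and of $\Bp(\OO(1))$. It contains $\pi^{-1}(U)$, and the last formula shows that it satisfies (i) if $U$ does.

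Given $z\in CH^*(Y\times S)$, the case $r=1$ provides $z'\in CH^*(X'\times S)$ which agrees with $\iota_*p^*z$ on $U'\times S$. Applying $p_*\iota^*$ over $U$, we find that $\pi_*z'$ agrees with $(-1)^{r-1}z$ on $U\times S$.
\cqfd

We now suppose that $E=L$ is a line bundle, and put $n=\dim X=m+1$. Then $L=\varphi^*\overline L$, where $\varphi:X\rightarrow\overline X$ is surjective with connected fibers, $\overline X$ is normal and $\overline L$ is ample. The map $\varphi$ is an isomorphism on $X^0=X\setminus\Bp(L)$, which contains $U$, so $\varphi$ is birational. The equation $f$ of $Y$ is a section of $\overline L$. It defines a Cartier divisor $\overline Y$ with $Y=\varphi^{-1}(\overline Y)$.

Let $\II=IC_{\overline X}[-n]$. By the decomposition theorem \cite{BBD}, $\II$ is a direct summand of $R\varphi_*\Q$, and we fix a splitting. Put
$$\VV_0={\rm Coker}\,\big(H^m(\overline X,\II)\rightarrow H^m(\overline Y,\II)\big),\qquad b=\dim\VV_0,\qquad k=b+1.$$
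When $L$ is ample, $\overline X=X$ and $\VV_0\cong H^m(Y)_{van}$.

\subsection{Tautological sums}

Write the points of $X^{2a}$ as $(x_1,\ldots,x_a,y_1,\ldots,y_a)$. A \emph{matching} is a bijection $\tau$ between two subsets of $\{1,\ldots,a\}$, possibly empty, whose cardinality is denoted by $|\tau|$. Let $M_\tau\subset X^{2a}$ be defined by $\varphi(x_i)=\varphi(y_{\tau(i)})$ for $i$ in the domain of $\tau$. Thus
$$M_\tau\cong (X\times_{\overline X}X)^{|\tau|}\times X^{2a-2|\tau|}.$$
Each of these $2a-|\tau|$ factors maps to $\overline X$. Intersecting a class $\gamma\in CH_*(M_\tau)$ with the corresponding pull-backs of $\overline Y$, as pseudo-divisors \cite[2.3]{Fu}, gives a class on $M_\tau\cap Y^{2a}$. We denote its image in $CH_*(Y^{2a})$ by $\gamma_{|Y}$.

A \emph{tautological sum of order $a$} is an expression
$$\sum_\tau\gamma_{\tau|Y}\in CH_{am}(Y^{2a}),\qquad \gamma_\tau\in CH_{a(n+1)-|\tau|}(M_\tau).$$
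If $\tau$ is a permutation, $\gamma_\tau$ restricts on the open set $(X^0)^a\subset M_\tau$ to a multiple $c_\tau$ of the fundamental class. We call $c_{id}$ the \emph{leading coefficient}. When $L$ is ample, $\gamma_{\tau|Y}$ is simply a product of diagonals and of a class coming from $X^{2a}$.

\begin{lemm}\label{nonzero}
A tautological sum of order $b$ with nonzero leading coefficient is not homologous to $0$.
\end{lemm}
{\bf Proof.} The space $H^m(\overline Y,\II)$ is a direct summand of $H^*(Y)=H^*(\overline Y,R\varphi_*\Q)$. Let $p:H^*(Y)\rightarrow\VV_0$ be the resulting projection, and let $e:\VV_0\rightarrow H^m(\overline Y,\II)$ be a linear section. We have $p\circ j^*=0$.

A class $\kappa\in H_{2n-i}(X\times_{\overline X}X)$ is the same as a morphism $R\varphi_*\Q\rightarrow R\varphi_*\Q[i]$ \cite[8.6]{CG}. Intersecting $\kappa$ with $\overline Y$ amounts to restricting this morphism to $\overline Y$: both operations are the base change to $Y$ of $\kappa$, seen as a bivariant class for the second projection. So $p\circ\kappa_{|Y}\circ e$ is zero if $i\neq0$, for degree reasons. If $i=0$, it is the scalar in ${\rm End}(\II)=\Q$ given by the multiplicity of $\kappa$ along $X^0$.

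Now view the tautological sum as an endomorphism $\Xi$ of $H^*(Y)^{\otimes b}$, and consider $p^{\otimes b}\circ\Xi\circ e^{\otimes b}$. If $\tau$ is not a permutation, some $y_i$ is unmatched, and $\tau$ contributes $0$ because $p\circ j^*=0$. If $\tau$ is a permutation, the K\"unneth decomposition of $[\gamma_\tau]$ shows that it contributes $\pm c_\tau$ times the corresponding permutation of the factors of $\VV_0^{\otimes b}$. These permutations are linearly independent, since $\dim\VV_0=b$.
\cqfd

The heart of the paper is that the situation changes at the next order, and does so in the Chow group.

\begin{prop}\label{relation}
There is a tautological sum of order $k=b+1$, with nonzero leading coefficient, which vanishes in $CH_{km}(Y^{2k})$.
\end{prop}

The proof occupies the next three subsections.

\subsection{A function with independent critical values}

Let $T$ and $\overline T$ be the total spaces of $L^{-1}$ and $\overline L^{-1}$, with zero sections $X$ and $\overline X$. Let $C={\rm Spec}\bigoplus_{i\geq0}H^0(\overline X,\overline L^i)$, with vertex $o$. The maps $T\rightarrow\overline T\rightarrow C$ are projective and birational. The second contracts $\overline X$ to $o$ and is an isomorphism elsewhere. We call their composite $\nu$.

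Sections of $\overline L^i$ are functions on these three spaces, homogeneous of degree $i$. Put
$$V=\bigoplus_{i=2}^dH^0(\overline X,\overline L^i),\qquad W=f+g\quad\text{for }g=g_2+\cdots+g_d\in V.$$
If $u$ is a local fiber coordinate on $T$, then
\begin{equation}\label{uv}
W=uv,\qquad v=f(x)+ug_2(x)+\cdots+u^{d-1}g_d(x).
\end{equation}
So the critical points of $W$ lying on $X$ are the points of $Y$, and at those points $u,v$ are part of a coordinate system.

Choose an algebraic Whitney stratification of $\overline X$ with connected strata, over which $\varphi$ is a stratified submersion, and whose open stratum lies in $\varphi(X^0)$. Pull it back to $C\setminus\{o\}$. By a critical point on $C\setminus\{o\}$ we mean a critical point of the restriction of $W$ to a stratum. Every critical point of $W$ on $T\setminus X$ lies above such a point.

We take $d$ even, and so large that the following conditions hold.

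\smallskip
(a) $V$ maps onto $\OO_\Sigma$ for every subscheme $\Sigma\subset C\setminus\{o\}$ of length at most $\ell=(k+1)\binom{n+3}{2}$.

(b) $\overline L^{d-1}$ and $\overline L^d$ are very ample. For each stratum $S$ of $\overline X$, some section of $\overline L^d$ vanishes transversally on all strata except at one point of $S$, where its restriction to $S$ has a nondegenerate critical zero.

\smallskip
For (a), note that the image of $\Sigma$ in $\overline X$ imposes independent conditions on $\overline L^i$ for $i\geq i_0(\ell)$, and that $\OO_\Sigma$ is generated over this image by any $\ell$ consecutive powers of the unit $u$. Condition (b) follows from Bertini's theorem. If $S$ is a point, it just asks that the section vanish there.

Let $K_0\subset\mathbb{C}$ be a countable algebraically closed field over which all these data are defined. We fix $g\in V$ with coordinates algebraically independent over $K_0$. They generate a field $K\cong K_0(V)$.

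\begin{lemm}\label{values}
The function $W$ has finitely many critical points $p_1,\ldots,p_\mu$ on $C\setminus\{o\}$, and at least $k+1$ of them lie in the open stratum. The values $w_i=W(p_i)$ are linearly independent over $\Q$.
\end{lemm}
{\bf Proof.} For a stratum $S$, let $\mathcal{K}_S$ be the variety of pairs $(g',p)$, where $g'\in V$ and $p$ is a critical point of $f+g'$ above $S$. By (a), it is an affine bundle over the stratum of $p$, irreducible of dimension $\dim V$. So over a dense open set $V^0\subset V$, each $\mathcal{K}_S$ is empty or a connected finite \'etale cover. By (a) again, we can prescribe $k+1$ nondegenerate critical points in the open stratum, and these persist under perturbation. This proves the first assertion.

Suppose that $\sum a_iw_i=0$ is a nontrivial rational relation. Among the points $p_i$ with $a_i\neq0$, let $p_1$ lie above a stratum $S$ of largest dimension. As $g$ is generic and $\mathcal{K}_S$ is irreducible, the relation holds for every $g'\in V^0$, for a numbering which respects the strata and in which $p_1$ is any prescribed critical point above $S$.

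Choose $g^0\in V$ such that $g^0_d$ is as in (b), with special point $x_0\in S$, and such that $g^0_{d-1}(x_0)\neq0$. Complete $C$ by a copy of $\overline X$ at infinity, with local equation $t=1/u=0$. Then $f+g'=t^{-d}G(x,t)$, where $G=g'_d+tg'_{d-1}+\cdots$. The critical points are the solutions with $t\neq0$ of
$$\partial_xG=0,\qquad d\cdot G=t\,\partial_tG,$$
where $\partial_x$ is taken along the stratum. By Whitney's condition A, these equations define a closed set of triples $(g',x,t)$.

For $g'=g^0$, the only solution with $t=0$ is $x_0$. It is a simple solution of the system on $S$, since the Hessian of $g^0_{d|S}$ is invertible and $(d-1)g^0_{d-1}(x_0)\neq0$. Moreover, $x_0$ lies in the closure of no other stratum of dimension $\leq\dim S$.

Now let a general $g'$ tend to $g^0$. Among the critical points above strata of dimension $\leq\dim S$, exactly one tends to infinity, and it lies above $S$. Its value $t^{1-d}\partial_tG/d$ is unbounded, while the other values stay bounded. Taking this point as $p_1$ contradicts the relation.
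\cqfd

\subsection{The determinant cycle}

For a function $F$ and a constructible complex $\mathcal{F}$, let $\phi_F\mathcal{F}$ be the restriction of $R\Gamma_{\{{\rm Re}\,F\leq0\}}\mathcal{F}$ to $\{F=0\}$. This vanishing cycle functor preserves perversity and commutes with proper direct images.

We use the Thom--Sebastiani theorem in the form given by Massey \cite{Ma}. For arbitrary complex spaces and constructible complexes, the natural map
$$\phi_{F}\mathcal{F}\boxtimes\phi_{F'}\mathcal{F}'\rightarrow\phi_{F+F'}(\mathcal{F}\boxtimes\mathcal{F}')_{|\{F=0\}\times\{F'=0\}}$$
is an isomorphism compatible with monodromy. It is induced by an inclusion of supports, so its iterates are compatible with permutations of the factors.

Since $IC_C$ is a summand of $R\nu_*\Q[n+1]$, its vanishing cycles for $W$ are supported at $o,p_1,\ldots,p_\mu$. By perversity they are vector spaces placed in degree $0$.

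\begin{lemm}\label{vertex}
The stalk $(\phi_WIC_C)_o$ is isomorphic to $\VV_0$.
\end{lemm}
{\bf Proof.} Let $\mathcal{F}$ be a complex on $\overline X$, with pull-back $\mathcal{F}'$ to $\overline T$. As $W$ vanishes on $\overline X$, there is a natural morphism
$$\mathcal{F}[-2]=(R\Gamma_{\overline X}\mathcal{F}')_{|\overline X}\rightarrow(\phi_W\mathcal{F}')_{|\overline X}.$$
For $\mathcal{F}=R\varphi_*\Q$, its target is supported on $\overline Y$ and it is an isomorphism along $\overline Y$. Indeed, this can be checked for the constant sheaf on $T$, where it follows from the local form (\ref{uv}). The same then holds for the summand $\mathcal{F}=\II$.

Let $\mathcal{G}$ be the direct image on $C$ of $IC_{\overline T}=\II'[n+1]$. We have just shown that the map from the costalk of $\mathcal{G}$ at $o$ to $(\phi_W\mathcal{G})_o$ induces the restriction
$$H^{*+m}(\overline X,\II)\rightarrow H^{*+m}(\overline Y,\II).$$
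By the decomposition theorem, $\mathcal{G}$ is the sum of $IC_C$ and of a complex supported at $o$. On the latter the map is bijective. On $IC_C$ it is zero in cohomology, since the costalk lies in positive degrees and the vanishing cycles in degree $0$. So the cokernel is $(\phi_WIC_C)_o$.
\cqfd

Let $\VV_i$ be the space of vanishing cycles of $IC_C$ at $p_i$, and let $b_i$ be its dimension. In the open stratum, $p_i$ is nondegenerate by generic smoothness, so $b_i=1$. Put
$$\VV=\VV_0\oplus\VV_1\oplus\cdots\oplus\VV_\mu,\qquad N=\dim\VV=b+\sum_{i\geq1} b_i,\qquad s_0=\sum_{i\geq1} b_iw_i.$$
The $b_i$ can be computed in \'etale cohomology, so they are constant on Galois orbits over $K$. Hence $s_0\in K$. The local monodromies define a quasi-unipotent automorphism of $\VV$. We write its determinant as $(-1)^\epsilon$, with $\epsilon\in\{0,1\}$.

For $a\geq1$, consider on $T^a\times\A^\epsilon$ the function
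$$F_a=W(z_1)+\cdots+W(z_a)+\epsilon z^d.$$
The variable $z$ is present only when $\epsilon=1$. The space $T^a\times\A^\epsilon$ is a vector bundle over $X^a$. Let $\TT_a$ be the closure of the graph of $F_a$ in the product of the projective completion of this bundle with $\A^1$. Then $F_a$ extends to a projective morphism $F_a:\TT_a\rightarrow\A^1$.

As $g_d$ defines a smooth divisor in $X$, the leading form $\sum g_d(z_i)+\epsilon z^d$ has no critical point outside the zero section. It thus defines a smooth divisor in the hyperplane at infinity. It follows that $\TT_a$ is smooth, and that all critical points of $F_a$ lie in $T^a\times\A^\epsilon$. In particular, every critical value of $F_a$ is a sum of at most $a$ of the $w_i$, with repetitions allowed. Since $N-k=\sum b_i-1$, Lemma \ref{values} gives:
\begin{equation}\label{noncrit}
s_0\text{ is not a critical value of }F_{N-k}.
\end{equation}

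\begin{prop}\label{omega}
Let $D=\dim\TT_N$. There is a $D$-dimensional cycle $\Omega$ on $F_N^{-1}(s_0)\times F_N^{-1}(s_0)$, defined over $K$ and invariant under the diagonal action of $\mathfrak{S}_N$, such that $\Omega\cdot\Delta_{\TT_N}\neq0$.
\end{prop}
{\bf Proof.} Let $\mathcal{C}\rightarrow\A^1$ be constructed like $\TT_N$, starting from the weighted projective completion of the cone $C^N\times\A^\epsilon$. There is a projective birational morphism $\TT_N\rightarrow\mathcal{C}$, so $IC_{\mathcal{C}}$ is a summand of the direct image of $\Q[D]$. In particular it has no vanishing cycles at infinity.

The sheaf $IC_{\mathcal{C}}$ is the intermediate extension of $IC_C^{\boxtimes N}\boxtimes\Q[\epsilon]$, so it is equivariant under $\mathfrak{S}_N$. Let $\mathcal{P}$ be the alternating part of its direct image on $\A^1$. If $\epsilon=1$, the $d$-th roots of unity also act on $z$, and we keep only the part on which they act by the character of order $2$. The corresponding part of the vanishing cycles of $z^d$ is a line with monodromy $-1$.

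By the Thom--Sebastiani theorem, the sum of the vanishing cycles of $\mathcal{P}$ over all points of $\A^1$ is $\bigwedge^N\VV$, tensored with this line if $\epsilon=1$. It has dimension one, lies in degree $0$ above $s_0$, and has trivial monodromy.

Now $\mathcal{P}$ is a summand of $RF_{N*}\Q[D]$, hence a sum of shifted simple perverse sheaves. One of them carries these vanishing cycles. If it had full support, it would come from a nontrivial irreducible local system on $\A^1\setminus\{s_0\}$, and the monodromy of such a system does not have the eigenvalue $1$. So it is the skyscraper sheaf $\Q_{s_0}$.

Lemma \ref{sky} gives a cycle with $\Omega\cdot\Delta_{\TT_N}\neq0$. By specialization we may take it to be defined over a finite extension of $K$. Its Galois conjugates and their translates by $\mathfrak{S}_N$ all have the same intersection number with the diagonal, and we take their sum.
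\cqfd

\subsection{Proof of Proposition \ref{relation}}\label{secrel}

For $x\in T^k$ put $W_k(x)=W(x_1)+\cdots+W(x_k)$. Let $Q=\TT_{N-k}$ and $q=s_0-F_{N-k}:Q\rightarrow\A^1$. Define
$$P=\{(x,w)\in T^k\times Q,\ W_k(x)=q(w)\},$$
$$H=\{(x,y)\in T^k\times T^k,\ W_k(x)=W_k(y)\}.$$
The varieties $\TT_N$ and $T^k\times Q$ share the open set $T^N\times\A^\epsilon$, on which $F_N^{-1}(s_0)$ coincides with $P$. By restriction and closure, $\Omega$ gives a cycle $\Omega'$ on $P\times P$.

Apply to $\Omega'$ the refined Gysin map of the diagonal $Q\rightarrow Q\times Q$. The result is a class on $H\times_{\A^1}Q$, which is projective over $H$. Its direct image is the partial trace
$$\rho\in CH_{k(n+1)}(H),$$
and it is defined over $K$.

We regard $\EE=T^{2k}$ as a vector bundle of rank $2k$ over $M=X^{2k}$. For a matching $\tau$, let $\EE_\tau\subset\EE_{|M_\tau}$ be the subbundle of rank $|\tau|$ on which matched coordinates have the same image in $\overline T$, and unmatched coordinates lie in $X$. Its total space is contained in $H$. For $\gamma\in CH_*(M_\tau)$, let $\EE_\tau(\gamma)\in CH_*(H)$ be the class of the pull-back of $\gamma$ to $\EE_\tau$.

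\begin{lemm}\label{spread}
There are $\beta\in CH^{k(n+1)-1}(\EE)$ and $\gamma_\tau\in CH_{k(n+1)-|\tau|}(M_\tau)$ such that
\begin{equation}\label{rho}
\rho=\beta_{|H}+\sum_\tau\EE_\tau(\gamma_\tau).
\end{equation}
\end{lemm}
{\bf Proof.} Let $\mathcal{H}\subset V\times\EE$ be the family of the varieties $H$ as $g$ varies, defined over $K_0$. Its generic fiber is $H$ over $K$, so $\rho$ is the restriction of a class on $\mathcal{H}$.

Let $\Sigma\subset\EE$ be the locus where $\sum g'(x_i)=\sum g'(y_i)$ for all $g'\in V$. The functions of $V$ vanish at $o$, and by (a) they take arbitrary values at any $2k$ other points of $C$. So this condition means that the $\nu(x_i)$ different from $o$ are a permutation of the $\nu(y_i)$ different from $o$. Thus $\Sigma=\bigcup_\tau\EE_\tau$.

Over $\Sigma$, the variety $\mathcal{H}$ is $V\times\Sigma$, and over $\EE\setminus\Sigma$ it is an affine bundle. The localization sequence and homotopy invariance \cite[1.8, 1.9]{Fu} give (\ref{rho}).
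\cqfd

\begin{lemm}\label{leading}
The multiplicity $c_{id}$ of $\gamma_{id}$ along $(X^0)^k$ is nonzero.
\end{lemm}
{\bf Proof.} We use local intersection numbers. Let $F$ be a holomorphic function on a complex manifold $Z$ of dimension $e$, let $\Lambda$ be a compact open subset of its critical locus, and let $\xi\in H^{BM}_{2e}(Z\times_{\mathbb{C}}Z)$. Near $\Lambda$, consider the graph $\Gamma\subset Z\times Z$ of a gradient flow of ${\rm Re}\,F$, for a small positive time. Since ${\rm Re}\,F$ increases strictly along nonconstant trajectories, $\Gamma$ meets $Z\times_{\mathbb{C}}Z$ only in the diagonal of $\Lambda$. So the number
$${\rm ind}_\Lambda(\xi)=\xi\cdot\Gamma$$
is defined. By homotopy it is independent of the metric and of the time. It depends only on the restriction of $\xi$ to a neighborhood of the diagonal of $\Lambda$.

Let $\Lambda_i$ be the critical set of $W$ above $p_i$. By Lemma \ref{values}, the critical locus of $F_N$ above $s_0$ is the disjoint union of the distinct translates under $\mathfrak{S}_N$ of $\prod_i\Lambda_i^{b_i}\times Y^b$. The indices of $\Omega$ at these pieces add up to $\Omega\cdot\Delta_{\TT_N}$, and they are equal by symmetry. So they have a common nonzero value.

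Number the critical points so that $p_1,\ldots,p_k$ lie in the open stratum, and view $p=(p_1,\ldots,p_k)$ as a point of $T^k$. Let $\Gamma$ be the graph of the flow of ${\rm Re}\,W_k$ near $p$, for a small time $\delta$. Let $\Gamma_t$, $0\leq t\leq\delta$, be the graphs of the flow of ${\rm Re}\,F_{N-k}$ near the compact fiber $Q'=q^{-1}(W_k(p))$. For every $t$, the manifold $\Gamma\times\Gamma_t$ meets $P\times P$ inside the diagonal of the compact set $\{p\}\times Q'$. Hence $\Omega'\cdot(\Gamma\times\Gamma_t)$ does not depend on $t$.

For $t=\delta$, this number is the sum of the indices of $\Omega$ at the pieces contained in $\{p\}\times Q$. There is at least one such piece, so the sum is nonzero. For $t=0$, the number is ${\rm ind}_p(\rho)$, by the projection formula. Thus $\rho$ does not vanish on any neighborhood of $(p,p)$.

On the other hand, $\beta$ has positive codimension, so it vanishes on a Zariski neighborhood of $(p,p)$ by the moving lemma. The only $\EE_\tau$ containing $(p,p)$ is $\EE_{id}$. So near this point (\ref{rho}) reads $\rho=c_{id}\Delta_{T^k}$, and $c_{id}\neq0$.
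\cqfd

It remains to transfer (\ref{rho}) to $R=Y^{2k}$. The linear part of the equation of $H$ along the zero section $M$ is the section $\sigma=(f(x_i),-f(y_i))$ of $\EE^\vee$. It vanishes transversally along $R$.

Blow up $M$ in $\EE$. The exceptional divisor is the bundle of lines $\mathbf{P}(\EE)$. The strict transform of $H$ meets it transversally in the smooth divisor $\mathbf{D}=\{\sigma=0\}$, whose class is $h=c_1(\OO(1))$. Inside $\mathbf{D}$, the subvariety $\Pi=\mathbf{P}(\EE_{|R})$ is the zero scheme of $\sigma$, seen as a regular section of $(\EE/\OO(-1))^\vee$. We write $\pi$ for the projections $\mathbf{P}(\EE)\rightarrow M$ and $\Pi\rightarrow R$.

Let $A\subset\A^1$ be the open set over which $q$ is smooth. By (\ref{noncrit}), it contains $0$. Let $\widehat H$ be a smooth Zariski neighborhood of $\mathbf{D}$ in the strict transform, on which $W_k(x)$ takes values in $A$. Then $\widehat H\setminus\mathbf{D}$ is open in $H$. For $\xi\in CH_*(H)$, choose a class $\widehat\xi$ on $\widehat H$ which agrees with $\xi$ outside $\mathbf{D}$, and set
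$$\Phi(\xi)=\pi_*(\widehat\xi_{|\Pi})\in CH_*(R)/CH_*(M)_{|R}.$$

This is well defined. Two choices differ by the image of a class $\alpha\in CH_*(\mathbf{D})$, and this image restricts to $-h\alpha$ on $\mathbf{D}$. If $\alpha'$ is the image of $\alpha$ in $\mathbf{P}(\EE)$, then $h\alpha=\alpha'_{|\mathbf{D}}$. So the ambiguity is $\pi_*(\alpha'_{|\Pi})=(\pi_*\alpha')_{|R}$, up to sign.

\begin{lemm}\label{phi}
We have $\Phi(\beta_{|H})=0$, $\Phi(\rho)=0$, and $\Phi(\EE_\tau(\gamma))=(-1)^{|\tau|-1}\gamma_{|Y}$.
\end{lemm}
{\bf Proof.} The fibers of $\Pi\rightarrow R$ have dimension $2k-1>0$. So $\Phi(\xi)=0$ whenever $\widehat\xi_{|\Pi}$ is pulled back from $R$. This applies to the pull-back of $\beta$.

For $\rho$, let $P_A\subset P$ be the part above $A$. It is smooth, because $q$ is smooth over $A$. For the same reason, $pr:\widehat H\times_{\A^1}Q\rightarrow\widehat H$ is smooth and projective. Consider the morphism of smooth varieties
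$$e:\widehat H\times_{\A^1}Q\rightarrow P_A\times P_A,\qquad (x,y,w)\mapsto((x,w),(y,w)).$$
Away from $\mathbf{D}$, it identifies its source with an open subset of the inverse image of the diagonal of $Q$, and it has codimension $\dim Q$. By \cite[6.2]{Fu}, we may therefore take $\widehat\rho=pr_*e^*\Omega'$. Above $\Pi$, the map $e$ factors through $\Pi\times q^{-1}(0)\rightarrow R\times q^{-1}(0)$. By base change, $\widehat\rho_{|\Pi}$ is pulled back from $R$.

In the last formula, both sides vanish if $\tau$ is empty. Otherwise we may suppose that $\gamma$ is a subvariety. The strict transform of $\EE_\tau(\gamma)$ meets $\mathbf{D}$ in $\mathbf{P}(\EE_{\tau|\gamma})$, with multiplicity one. On this variety we have an exact sequence
$$0\rightarrow\EE_\tau^\perp\rightarrow(\EE/\OO(-1))^\vee\rightarrow(\EE_\tau/\OO(-1))^\vee\rightarrow0,$$
and $\sigma$ is a section of $\EE_\tau^\perp$. This last bundle is the sum of one copy of $\overline L$ for each factor of $M_\tau$, and the components of $\sigma$ are $\pm f$. By the excess formula \cite[6.3]{Fu}, the restriction to $\Pi$ is the pull-back of the intersection of $\gamma$ with the divisors $\overline Y$, multiplied by the top Chern class of $(\EE_\tau/\OO(-1))^\vee$. That Chern class has degree $(-1)^{|\tau|-1}$ on the fibers.
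\cqfd

Applying $\Phi$ to (\ref{rho}), we find that $\sum_{\tau\neq\emptyset}(-1)^{|\tau|-1}\gamma_{\tau|Y}$ is the restriction of a class on $M=M_\emptyset$. Subtracting this restriction gives a tautological sum of order $k$ which vanishes in the Chow group. Its leading coefficient is nonzero by Lemma \ref{leading}. This proves Proposition \ref{relation}.
\cqfd

\subsection{End of the proof of Theorem \ref{main}}

Assume (i), and let $\theta$ be as in Lemma \ref{theta}. Take the relation $\sum_\tau\gamma_{\tau|Y}=0$ of Proposition \ref{relation} and restrict it to the open set where $x_k\in U$. The word ``ambient'' now refers to the variable $x_k$.

If $k$ is not in the domain of $\tau$, the class $\gamma_{\tau|Y}$ is ambient by its definition. Suppose that $\tau(k)=i$. Since $X^0\times_{\overline X}X$ is the diagonal of $X^0$, we have
$$\gamma_{\tau|Y}=\Delta_Y(x_k,y_i)\cdot\eta_\tau.$$
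Here $\eta_\tau$ does not involve $y_i$. It is restricted from the class on $X^0\times Y^{2b}$ obtained by intersecting $\gamma_\tau$ with $\overline Y$ in the other factors only, so it is ambient.

Now apply the correspondence $\theta$ to each of the variables $y_1,\ldots,y_b$. Ambient terms stay ambient. If $\tau(k)=i\leq b$, the factor $\Delta_Y(x_k,y_i)$ becomes $\theta(x_k,y_i)$, so the term becomes ambient. Only the terms with $\tau(k)=k$ remain. Let $\Xi\in CH^{bm}(X^0\times Y^{2b})$ be the sum of their classes $\eta_\tau$, and let $\Xi'$ be its image under these correspondences. We have shown that
\begin{equation}\label{last}
\Delta_Y(x_k,y_k)\cdot\Xi'\quad\text{is ambient.}
\end{equation}

For $x\in X^0$, the restriction $\Xi_x\in CH^{bm}(Y^{2b})$ is a tautological sum of order $b$, with the same leading coefficient as our relation. By Lemma \ref{nonzero}, it is not homologous to $0$. As $\theta$ acts as the identity on cohomology, neither is $\Xi'_x$. Since homological and numerical equivalence coincide, there is $\Theta\in CH^{bm}(Y^{2b})$ with
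$$\lambda=\deg(\Xi'_x\cdot\Theta)\neq0.$$
Multiply (\ref{last}) by $\Theta$ and push forward to the variables $(x_k,y_k)$. The result is the restriction of $\lambda\Delta_Y$ to $U\times Y$, which is therefore ambient. This is condition (ii).
\cqfd

\section{Consequences and further applications}\label{sec3}

\subsection{Proofs of the corollaries}

{\bf Proof of Corollary \ref{cor1}.} Choose a closed subset $Z\subset Y$ of codimension $\geq c$ which contains $Y\cap\Bp(E)$ and supports $N^cH^*(Y)$. Then $U=Y\setminus Z$ satisfies (i). As $CH^i(Y)=CH^i(U)$ for $i<c$, condition (ii) gives the surjectivity of $j^*$. It also gives
$$\Delta_Y=\alpha_{|Y\times Y}+\beta\quad\text{in }CH^m(Y\times Y),$$
with $\alpha\in CH^m(X\times Y)$ and $\beta$ supported on $Z\times Y$. For $z\in CH_i(Y)$ with $i<c$, the pull-back of $z$ to a resolution of $Z$ vanishes for dimension reasons, so $\beta_*z=0$. Hence $z=\alpha_*j_*z$.
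\cqfd

\noindent{\bf Proof of Corollary \ref{cor2}.} For $E$ ample, the Lefschetz theorems \cite[7.1]{Laz} and the Hodge--Riemann relations give $H^*(Y)=j^*H^*(X)\oplus H^m(Y)_{van}$. So Corollary \ref{cor1} applies. If $z\in CH_i(Y)$ is homologous to $0$ and $i<c$, then $j_*z=0$ by the hypothesis on $X$, and therefore $z=0$. The converse is the Bloch--Srinivas statement recalled in the introduction, since algebraic classes of degree $m$ lie in $N^cH^m(Y)$ when $2c\leq m$.
\cqfd

\noindent{\bf Proof of Corollary \ref{cor3}.} Conjecture \ref{ghc} contains the Hodge conjecture, hence the Lefschetz standard conjecture. A sub-Hodge structure of $H^*(Y)$ complementary to $j^*H^*(X)$ has no component of type $(p,q)$ with $p<c$. So it lies in $N^cH^*(Y)$, and Corollary \ref{cor1} applies.
\cqfd

\subsection{Zero-cycles and singular ambient varieties}

For $0$-cycles on divisors, bigness can replace ampleness altogether.

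\begin{coro}\label{zero}
Assume Conjecture \ref{ghc} for all varieties. Let $Y\subset X$ be a smooth, big and semiample divisor such that $h^0(K_X+Y)=h^0(K_X)$. Then $CH_0(Y)\rightarrow CH_0(X)$ is injective.
\end{coro}
{\bf Proof.} By Kawamata--Viehweg vanishing, $H^i(\OO_X(-Y))=0$ for $i<n$. By Serre duality and the hypothesis, $H^n(\OO_X(-Y))\rightarrow H^n(\OO_X)$ is injective. So $H^i(\OO_X)\rightarrow H^i(\OO_Y)$ is onto for all $i$. In particular $Y$ is connected, hence irreducible. It dominates the divisor $\overline Y$, so it is not contained in $\Bp(\OO_X(Y))$. Apply Corollary \ref{cor3} with $c=1$.
\cqfd

\begin{example}{\rm
Consider a nondegenerate Laurent polynomial in $n\geq2$ variables whose Newton polytope has dimension $n$ and no interior lattice point. In a suitable smooth projective toric variety $X$, it defines a smooth, big and base point free divisor $Y$ with $h^0(K_X+Y)=0$. In general $Y$ is not ample. By Corollary \ref{zero}, Conjecture \ref{ghc} implies $CH_0(Y)=\Q$ for all these hypersurfaces.}
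\end{example}

\begin{example}{\rm
Let $Y$ be a smooth ample Cartier divisor in a normal projective variety $\overline X$, whose singularities away from $Y$ are arbitrary. Theorem \ref{main} applies to a resolution $X$ of $\overline X$ which is an isomorphism near $Y$, and to every open set $U\subset Y$. This covers quotients $Y'/G\subset X'/G$, where a finite group $G$ acts on $X'$ and acts freely on an invariant smooth ample divisor $Y'$. In contrast with \cite[Section 3]{V1}, nothing is assumed about the family of invariant divisors.}
\end{example}

\begin{example}{\rm
A smooth theta divisor $Y$ in a principally polarized abelian variety $X$ satisfies $h^0(K_X+Y)=h^0(K_X)=1$. Corollary \ref{zero} applies to it, although the linear system $|Y|$ is a single point.}
\end{example}

\end{document}
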